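\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\parskip \smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\def\Z{\mathbb{Z}}
\def\TT{\mathcal{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\oo}[1]{\overline{#1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{\bf Equilibrium or jamming: fixed points and long tandems of queues
with heavy-tailed service times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider single-server queues in series, with i.i.d.\ service times whose
distribution $F$ has a finite mean. A fixed point is a stationary arrival
process which a stable queue reproduces, in law, as its departure process.
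We prove that a fixed point exists if and only if
\[
\int_0^\infty x^{1/3}(1-F(x))^{2/3}\,dx<\infty .
\]
This answers the existence question of Mairesse and Prabhakar, and shows that
a finite variance is not enough. The same test governs the load at an
individual station deep in the network. If the integral converges, the
stationary sojourn time at station $n$ is tight in $n$. If it diverges, then
for every stationary input, however light, this sojourn time tends to
infinity in probability, and the output of station $n$ converges to that of a
server which is never idle.
\\[2mm]
{\footnotesize {\em AMS subject classifications.}
Primary 60K25, 60K35; secondary 60G70, 60G10, 90B15.}
\end{abstract}

\section{Introduction}

The subject of this paper is the stationary load at a single station of a
long feedforward network with heavy-tailed service times. The network consists
of identical first-come-first-served queues in series. The waiting time at
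each station is the maximum of a random walk with heavy-tailed increments,
modulated by the output of all the earlier stations. Our aims are
(a) to determine the service time distributions for which this modulation can
reproduce itself from one station to the next,
(b) to describe a distant station when it cannot, and
(c) to do both with no regularity assumption on the tail and no mixing
assumption on the input.

Throughout, $F$ is the service time distribution, $\oo F=1-F$, and the mean
$b$ of $F$ is positive and finite. A \emph{fixed point} is a stationary
sequence of interarrival times for which the queue is stable and the
interdeparture times have the same law as the input. By the theorem of Burke
(1956), Poisson processes are fixed points when $F$ is exponential. Mairesse
and Prabhakar (2003) asked whether fixed points exist for an arbitrary $F$
with finite mean. They proved that, if $F$ is nondegenerate and
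\begin{equation}\label{MP}
\int_0^\infty \oo F(x)^{1/2}\,dx<\infty,
\end{equation}
then there is an ergodic fixed point with mean interarrival time $a$ for each
$a$ in an unbounded subset of $(b,\infty)$. Condition \eqref{MP} is slightly
stronger than finiteness of the variance. As far as we know, it has remained
unknown whether there is any $F$ with finite mean and no fixed point.

In the first part of the paper (Section~\ref{sec:fixed}) we settle this
question. Theorem~\ref{fixed} states that a fixed point exists if and only if
\begin{flalign*}
\text{\bf (F)}\qquad & \int_0^\infty x^{1/3}\,\oo F(x)^{2/3}\,dx<\infty. &
\end{flalign*}
In particular there is none when the variance is infinite, and
Example~\ref{example} gives distributions with finite variance and no fixed
point.

The main work lies in the proof of nonexistence. When (F) fails, the time
spent by a customer in the first $n$ stations grows faster than linearly in
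$n$. A fixed point would therefore have an infinite mean sojourn time. This is
not yet a contradiction, since a single stable queue with infinite service
variance already has that property. We argue as follows. Under a fixed point,
the sojourn times of one customer at successive stations form a stationary
sequence. If such a sequence has infinite mean, its running averages must,
with probability bounded away from zero, exceed their typical final value by a
large factor. In a tandem this can happen only through a single big service
time. But a big service time also opens a gap in the stream of customers, and
the gap survives through many stations. Since the gaps have a finite mean, big
service times are too rare to produce the required excursions.

We now describe earlier work. Mountford and Prabhakar (1995) proved that the
output of a long exponential tandem converges to a Poisson process. Chang
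(1994) and Prabhakar (2003) obtained uniqueness and attractiveness of fixed
points for general service times, assuming their existence. Georgiou,
Rassoul-Agha and Sepp\"al\"ainen (2017) used fixed points to construct
Busemann functions in last-passage percolation. Our construction of fixed
points by averaging, and our proof of their ergodicity, adapt the methods of
these papers and of Mairesse and Prabhakar.

The total time spent in a long tandem is a last-passage time; see Glynn and
Whitt (1991) and Baccelli, Borovkov and Mairesse (2000). Martin (2002, 2004),
improving on Cox, Gandolfi, Griffin and Kesten (1993), showed that it grows
linearly under \eqref{MP}. Ganguly, Ginsburg and Nam (2024) showed that a
finite variance does not suffice. Very recently Baslingker, Spivak and Vir\'ag
(2026a, 2026b) found the exact condition for linear growth, together with
finite-size bounds. By Propositions~\ref{upper} and \ref{lower} below, linear
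growth is equivalent to (F). Thus the test (F) for linear growth is theirs,
and we claim no novelty for it, or for the orders of magnitude in those two
propositions. We prove the propositions because we need them for long thin
boxes and with a particular remainder term. What is new here is that the same
test decides the existence of an equilibrium and the behaviour of individual
stations.

In the second part (Section~\ref{sec:distant}) we feed the tandem with an
arbitrary stationary input. Theorem~\ref{distant} gives a dichotomy. Under (F)
the sojourn time at station $n$ is tight in $n$. Otherwise the network jams at
every traffic intensity: the sojourn time tends to infinity in probability,
and almost all customers find the server busy, although every station is
stable.

Our motivation comes from Foss, Konstantopoulos and Zachary (2007). They found
the tail of the maximum of a modulated heavy-tailed random walk by the
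principle of a single big jump, with a view to the stationary load of
individual stations in feedforward L\'evy networks, where each node provides
the background for the next. For the classical tandem considered here, tail
asymptotics with a fixed number of stations were obtained by Baccelli,
Schlegel and Schmidt (1999) and Baccelli and Foss (2004). Our results determine
whether the load itself stays bounded as this modulation is iterated.

The Appendix contains a reverse maximal inequality, a comparison lemma for
passage times, and the proof of ergodicity.

\section{Fixed points}\label{sec:fixed}

\subsection{Definitions and main result}

Customers $i\in\Z$ pass in order through stations $n=1,2,\dots$, each with one
server and unlimited waiting room. The service times $\sigma_{i,n}$ are
i.i.d.\ with distribution $F$, and $\sigma$ denotes a generic one. Let
$I_{i,0}\ge0$ be the time between the arrivals of customers $i-1$ and $i$. We
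call $(I_{i,0},\,i\in\Z)$ an \emph{input} if
\begin{flalign*}
\text{\bf (I1)}\quad & \text{it is stationary and independent of the service
times,} &\\
\text{\bf (I2)}\quad & \text{its pathwise mean }
\hat I:=\lim_{L\to\infty}\frac1L\sum_{i=1}^L I_{i,0}
\text{ satisfies } b<\hat I<\infty \text{ a.s.} &
\end{flalign*}
By Loynes (1962), applied to the ergodic components of the input, each station
has a unique finite stationary regime. Let $T(i,0)$ be the arrival time of
customer $i$, and $T(i,n)$ the time at which this customer leaves station $n$,
so that
\[
T(i,n)=\max\bigl(T(i-1,n),T(i,n-1)\bigr)+\sigma_{i,n}.
\]
The interdeparture times $I_{i,n}=T(i,n)-T(i-1,n)$ and the sojourn times
$J_{i,n}=T(i,n)-T(i,n-1)$ satisfy
\begin{equation}\label{rec}
I_{i,n}=\sigma_{i,n}+(I_{i,n-1}-J_{i-1,n})^+,\qquad
J_{i,n}=\sigma_{i,n}+(J_{i-1,n}-I_{i,n-1})^+ .
\end{equation}
Every row $I_{\cdot,n}$ is stationary with the same pathwise mean $\hat I$.
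An input is a \emph{fixed point} if $I_{\cdot,1}$ has the same law as
$I_{\cdot,0}$. It need not be ergodic.

\begin{theorem}\label{fixed}
The following are equivalent:
\begin{itemize}
\item[(i)] the condition (F) holds;
\item[(ii)] there exists a fixed point;
\item[(iii)] for each $a$ in an unbounded subset of $(b,\infty)$ there exists
an ergodic fixed point with mean $a$.
\end{itemize}
\end{theorem}

\begin{remark}
Mairesse and Prabhakar also conjectured that, when fixed points exist, every
$a>b$ occurs as a mean. We do not prove this.
\end{remark}

We shall use the usual representation by passage times. A \emph{path} is a
sequence of sites of $\Z^2$, each step of which increases one coordinate by
one. Its \emph{weight} is the sum of the service times along it. Let $G(m,n)$
be the largest weight of a path in the box $\{1-m,\dots,0\}\times\{1,\dots,n\}$,
and put $G(m,0)=0$. With $A_m=I_{1-m,0}+\dots+I_{0,0}$ and $A_0=0$, we have
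\begin{equation}\label{loynes}
D_n:=J_{0,1}+\dots+J_{0,n}=\max_{m\ge1}\bigl(G(m,n)-A_{m-1}\bigr);
\end{equation}
see, for example, Baccelli, Borovkov and Mairesse (2000).

Let $Q(u)=\inf\{x\ge0:\oo F(x)\le u\}$ for $0<u\le1$. For $j,k\ge0$ define
\[
w_j=Q(4^{-j}),\qquad q_j=2^{-j}w_j,\qquad
V_k=\Bigl(\sum_{j\le k}q_j^{4/3}\Bigr)^{3/4},\qquad V=\lim_{k\to\infty}V_k .
\]
By Fubini's theorem,
$\int_0^1Q(u)^{4/3}u^{-1/3}\,du=2\int_0^\infty x^{1/3}\oo F(x)^{2/3}\,dx$.
Since $Q$ is monotone, (F) is therefore equivalent to $V<\infty$. Also
$4^{-j}w_j\le\int_0^{4^{-j}}Q(u)\,du$, and so
\begin{equation}\label{qsmall}
q_j\le 2^jb,\qquad V_k=o(2^k)\quad\text{as }k\to\infty .
\end{equation}

\begin{remark}
The variance is finite if and only if $(q_j)\in\ell^2$, and \eqref{MP} holds
if and only if $(q_j)\in\ell^1$. The condition (F), that
$(q_j)\in\ell^{4/3}$, lies strictly between the two.
\end{remark}

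\subsection{Uniform bounds for passage times through long boxes}

The constants in the next two propositions are absolute. This is important,
since we apply them to truncations of $F$ which vary with the size of the box.
In both proofs we take $\sigma_{i,n}=Q(U_{i,n})$, with $U_{i,n}$ i.i.d.\
uniform on $(0,1)$. The box has $h=2^l$ rows and $m=4^rh$ columns. We divide
each row into $h$ \emph{cells} of $4^r$ consecutive sites, so that the cells
form an $h\times h$ square. A site is \emph{$j$-large} if its uniform variable
is at most $4^{-(r+j)}$. A cell contains on average $4^{-j}$ such sites.

The upper bound combines the union bounds used for greedy lattice animals with
adaptive dyadic approximation in the manner of Birman and Solomjak (1967).

\begin{proposition}\label{upper}
There is a constant $C_0$ such that, for every $F$ with $V<\infty$ and every
integer $r\ge0$,
\begin{equation}\label{eq:upper}
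\sum_{h=1,2,4,\dots}
E\Biggl[\biggl(\Bigl(\frac{G(4^rh,h)}{4^rh}-C_0(b+2^{-r}V)\Bigr)^{\!+}
\biggr)^{3/2}\Biggr]
\le C_0\,2^{-3r/2}\sum_j q_j^{3/2}.
\end{equation}
In particular, for another constant $C_0'$ and all such $h$,
\begin{equation}\label{eq:mean}
EG(4^rh,h)\le C_0'\,4^rh\,(b+2^{-r}V).
\end{equation}
\end{proposition}

\begin{proof}
Here $C$ denotes absolute constants. It is enough to bound the total weight of
the cells on a corner-to-corner path of cells. Label the cell
$(x,z)\in\{0,\dots,h-1\}^2$ by $(t,y)=(x+z,x-z)$, and put $n=2h$. A path of
cells, prolonged by two steps, becomes the graph of a function $f$ on $[0,n]$
with $f(0)=f(n)=0$ and slope $\pm1$ on each unit interval.

\emph{Step 1: the roughness of a path.} Let $\Delta$ range over the dyadic
subintervals of $[0,n]$ of length $|\Delta|\ge1$. Write
$f=\sum_{|\Delta|\ge2}d_\Delta\Lambda_\Delta$, where $\Lambda_\Delta$ is the
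symmetric tent function of height one on $\Delta$. The derivatives of the
tents are orthogonal, so $\sum 4d_\Delta^2/|\Delta|=n$. Put $\omega_\Delta=1$
if $|\Delta|=1$. Otherwise put
$\omega_\Delta=|d_\Delta|+\max(\omega_{\Delta'},\omega_{\Delta''})$, where
$\Delta',\Delta''$ are the halves of $\Delta$. On $\Delta$, the function $f$
is within $\omega_\Delta$ of its chord. Since
$\omega_\Delta^2\le3d_\Delta^2+\frac32(\omega_{\Delta'}^2+\omega_{\Delta''}^2)$,
the sum $S=\sum\omega_\Delta^2/|\Delta|$ satisfies $S\le n+\frac34n+\frac34S$.
Hence $S\le7n$.

Let $s_\Delta=(|\Delta|\omega_\Delta)^{1/2}
=(\omega_\Delta^2/|\Delta|)^{1/4}|\Delta|^{3/4}$. For $i\ge0$, say that
$\Delta$ is in class $i$ if $2^i<s_\Delta\le2^{i+1}$, and let $\tau_i$ be the
number of such intervals. Passing from an interval to its parent multiplies
$s_\Delta$ by at least $\sqrt2$. So no three intervals of one class are
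nested, and their total length is at most $2n$. By H\"older's inequality,
$(2^i\tau_i)^4\le(2n)^3\sum_{\text{class }i}\omega_\Delta^2/|\Delta|$.
Therefore
\begin{equation}\label{rough}
\sum_{i\ge0}(2^i\tau_i)^4\le56\,n^4 .
\end{equation}

\emph{Step 2: counting large sites.} Fix $j$ with $0\le j\le l$. Put
$\delta_\Delta=4^j/|\Delta|$ and
\[
\TT=\{\Delta:s_\Delta>2^j\}=\{\Delta:\omega_\Delta>\delta_\Delta\}.
\]
This is a binary tree, possibly empty. The maximal intervals outside $\TT$,
which we call leaves, partition $[0,n]$, and there are $|\TT|+1$ of them. For
$\Delta\in\TT$ let $z_\Delta$ be $d_\Delta/\delta_\Delta$ rounded towards zero.
Call $(\TT,(z_\Delta))$ the \emph{code} of $f$, and define its cost by
\[
\kappa_j=1+|\TT|+\sum_{\Delta\in\TT}\log_2(1+|z_\Delta|).
\]
There are at most $4^p$ binary trees with $p$ nodes. Hence, for a large enough
absolute constant $c$, the sum of $e^{-c\kappa_j}$ over all codes is at most
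one.

The code determines $\tilde f=\sum_{\Delta\in\TT}\delta_\Delta z_\Delta
\Lambda_\Delta$. On a leaf $\Delta$ we have $1\le\omega_\Delta\le\delta_\Delta$,
and the rounding errors of its ancestors add up to at most $\delta_\Delta$.
So $|f-\tilde f|\le2\delta_\Delta$ on $\Delta$. Thus the path lies in a set of
cells which is determined by the code and contains at most
$|\Delta|(4\delta_\Delta+1)\le5\cdot4^j$ cells for each leaf. The number $B$
of $j$-large sites in this set is binomial with mean at most $5\kappa_j$, so
$Ee^B\le e^{10\kappa_j}$. A union bound over codes gives a random variable
$R_j\ge0$, with $P(R_j>x)\le e^{-x}$, such that every path of cells contains at
most $(c+10)\kappa_j+R_j$ sites which are $j$-large.

If $\Delta$ is in class $i\ge j$, then
$|z_\Delta|\le s_\Delta^2/4^j\le4^{i+1-j}$. Hence
\[
2^j\kappa_j\le2^j+\sum_{i\ge j}\bigl(2(i-j)+4\bigr)2^{-(i-j)}\,2^i\tau_i .
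\]
By \eqref{rough} and Young's convolution inequality, every path satisfies
\begin{equation}\label{costs}
\Bigl(\sum_{j=0}^l(2^j\kappa_j)^4\Bigr)^{1/4}\le Ch .
\end{equation}

\emph{Step 3: adding the weights.} A site which is $j$-large but not
$(j+1)$-large has weight at most $w_{r+j+1}=2^{r+j+1}q_{r+j+1}$. By
\eqref{costs} and H\"older's inequality, such sites with $0\le j\le l$
contribute at most
\[
C2^rhV+2^rh\sum_{j=0}^l2^{j+1-l}q_{r+j+1}R_j
\]
to any path.

For $j>l$, let $B_j$ be the number of $j$-large sites in the whole box. It is
binomial with mean $4^{l-j}\le1$, so $EB_j^{3/2}\le EB_j^2\le2\cdot4^{l-j}$.
These levels contribute at most $2^rh\sum_{j>l}2^{j+1-l}q_{r+j+1}B_j$.

The sites which are not $0$-large have weight at most $w_r$, and we may suppose
that $w_r>0$. A path of cells contains at most $2m$ sites. Since $e^x\le1+2x$
on $[0,1]$, the contribution $X$ of these sites to a given path satisfies
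$Ee^{X/w_r}\le e^{4mb/w_r}$. There are at most $2^n$ paths. So, on every path,
$X\le4mb+nw_r+w_rR$, where $P(R>x)\le e^{-x}$.

Since $2^rh=2^{-r}m$ and $w_r=2^rq_r$, these three bounds give
\[
\frac{G(m,h)}m\le C(b+2^{-r}V)+2^{-r}Z_l,\qquad
\|Z_l\|_{3/2}\le C\sum_j2^{-|j-r-l|/3}q_j .
\]
Young's inequality yields \eqref{eq:upper}. Finally \eqref{eq:mean} follows
because $(\sum q_j^{3/2})^{2/3}\le V$.
\end{proof}

The lower bound is a multiscale construction of the kind introduced by
Ganguly, Ginsburg and Nam (2024).

\begin{proposition}\label{lower}
There is a constant $c_0>0$, and for each $\epsilon>0$ an integer
$K_\epsilon$, such that for every $F$, all integers $r,l\ge0$, $h=2^l$ and
$m=4^rh$,
\[
P\bigl(G(K_\epsilon m,h)\ge m\,(c_02^{-r}V_{r+l}-b)\bigr)\ge1-\epsilon .
\]
\end{proposition}

\begin{proof}
A box of width $Km$ contains $K$ disjoint boxes of width $m$. It is therefore
enough to obtain the bound for $G(m,h)$ with probability $1/28$. Put $k=r+l$
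and $W=(\sum_{j=8}^{l-8}q_{r+j}^{4/3})^{3/4}$. By \eqref{qsmall}, and since
$q_j\le2^{k-j}q_k$ for $j\le k$,
\begin{equation}\label{split}
V_k\le2^{r+8}b+W+2^8q_k .
\end{equation}
The box has $4^k$ sites, so with probability at least $1/2$ it contains a
weight of at least $w_k=2^kq_k$. We show that
\begin{equation}\label{Wbound}
P\bigl(G(m,h)\ge2^kW/(28\cdot128)\bigr)\ge1/28 .
\end{equation}
Since $2^k=2^{-r}m$, the result then follows from \eqref{split}, on using
whichever of $W$ and $q_k$ is the larger.

Assume $W>0$. Put $\beta_j=(q_{r+j}/W)^{1/3}$ for $8\le j\le l-8$, put
$\beta_0=\beta_l=1$, and let the other $\beta_j$ be zero. Define
$\gamma_j=\max_i\beta_i2^{-|i-j|/2}$. Then $\beta_j\le\gamma_j\le1$ and
$\sum\gamma_j^4\le5$. For $8\le j\le l-8$, let $\ell_j$ be the power of two
with
\[
\gamma_j/16<2^j/\ell_j\le\gamma_j/8,
\]
and put $\delta_j=4^j/\ell_j$. From
$\gamma_j\ge\max(2^{-j/2},2^{-(l-j)/2})$ we get $\delta_j\ge1$ and
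$\ell_j\le h$. From $\gamma_{j+8}\le16\gamma_j$ we get
$\ell_{j+8}\ge8\ell_j$. Choose a residue class $\mathcal J$ modulo $8$ in
$\{8,\dots,l-8\}$ such that $\sum_{j\in\mathcal J}q_{r+j}\beta_j\ge W/8$.

Label the cells $(x,t)$, where $t$ is the row. We select cells on the graph of
a piecewise linear function $x=f(t)$, $0\le t\le h$. Start with $f(t)=t$, and
take the $j\in\mathcal J$ in decreasing order. At stage $j$, call a dyadic
interval of length $\ell_j$ \emph{free} if its interior contains no row
selected earlier, so that $f$ is linear on it, and if $|f'-1|\le1/4$ there.
The \emph{candidates} of a free interval are the cells $(x,t)$ with $t$ in its
middle half and $|x-f(t)|\le\delta_j$. There are at least
$\ell_j\delta_j/2=4^j/2$ of them. If some candidate contains a $j$-large site,
select the first such candidate. Then replace $f$ on this interval by the
function with two linear pieces which has the same end values and passes
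through the selected cell.

This changes $f'$ by at most $4\delta_j/\ell_j\le\gamma_j^2/16$. So $f'$ stays
in $[1/2,3/2]$, and all candidates lie in the square. Selected cells remain on
the graph at later stages. They are therefore strictly increasing in both
coordinates, and one path can visit the best site of each. The changes of $f'$
made at different stages are orthogonal in $L^2[0,h]$, so at all stages
$\int_0^h(f'-1)^2\le5h/256$. Hence $|f'-1|>1/4$ on a set of measure at most
$5h/16$. The rows selected before stage $j$ number at most
$(h/\ell_j)(8^{-1}+8^{-2}+\cdots)\le h/(7\ell_j)$. It follows that at least
half of the intervals at stage $j$ are free.

The earlier stages depend only on which cells contain $i$-large sites for
$i\ge j+8$. Given this information the cells are independent, and each
contains a $j$-large site with probability at least
$4^{-j}/2-4^{-j-8}\ge4^{-j}/3$. So each free interval yields a selected cell
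with conditional probability at least $1-e^{-1/6}>1/7$. Let $X$ be the sum of
$w_{r+j}$ over the selected cells, $j$ being the stage of selection. Then
$G(m,h)\ge X$, and
\[
X\le X^*:=\sum_{j\in\mathcal J}w_{r+j}\frac h{\ell_j},\qquad
EX\ge\frac{X^*}{14},\qquad
X^*\ge\frac{2^k}{16}\sum_{j\in\mathcal J}q_{r+j}\beta_j\ge\frac{2^kW}{128}.
\]
The first two inequalities give $P(X\ge X^*/28)\ge1/28$, and \eqref{Wbound}
follows.
\end{proof}

\begin{lemma}\label{linear}
Suppose that (F) holds, and let $\theta>0$. There are a constant $C$ and an
a.s.\ finite random variable $\xi$ such that, for all $m,h\ge1$,
\[
G(m,h)\le(b+\theta)m+Ch+\xi,\qquad EG(m,h)\le(b+\theta)m+Ch .
\]
\end{lemma}

\begin{proof}
Suppose first that $F$ has bounded support. Choose $t>0$ with
$Ee^{t\sigma}\le e^{t(b+\theta/2)}$, and put $x=e^{-t\theta/4}$. The number of
corner-to-corner paths is at most $\binom{m+h}h\le x^{-m}(1-x)^{-h}$. So, for
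large $C$,
\[
\sum_{m,h\ge1}E\exp\bigl\{t\bigl(G(m,h)-(b+\theta)m-Ch\bigr)\bigr\}<\infty .
\]
This gives the first bound with $E\xi^+<\infty$, and hence also the second.

In general, split each weight as $\sigma\1(\sigma\le M)+\sigma\1(\sigma>M)$,
and let $G'$ be the passage time for the second part. The values of $b$ and
$V$ for this part tend to zero as $M\to\infty$. Fix $\eta>0$.
Proposition~\ref{upper} with $r=0$, and the Borel--Cantelli lemma, show that
for large $M$ we have $EG'(h,h)\le\eta h$ for all powers of two $h$, and a.s.\
$G'(h,h)\le\eta h$ for all but finitely many of them. Every $m\times h$ box
lies in such a square of side at most $2(m+h)$. Now take $\eta=\theta/4$, and
apply the bounded case, with $\theta/2$, to the first part.
\end{proof}

\subsection{Proof of Theorem~\ref{fixed}}

It is clear that (iii) implies (ii). We begin with the central implication.

\begin{proof}[Proof that (ii) implies (i)]
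Suppose that $V=\infty$ and that the input is a fixed point. The input and
output have the same pathwise mean, so conditioning on the range of $\hat I$
gives another fixed point. We may therefore assume that
\[
b+4\theta\le\hat I\le a\quad\text{a.s.}
\]
for constants $\theta>0$ and $a<\infty$. Then $EI_{0,0}\le a$. Write
$p(y)=P(I_{0,0}>y)$. All the rows $I_{\cdot,n}$ have the same law, and each is
independent of the service times at later stations. Hence the sequence
$(J_{0,n},\,n\ge1)$ is stationary.

Let $H=2^l$, and let $\lambda=\lambda(H)$ be the larger of $1$ and a median of
$D_H/H$. Define the integer $r$ by $\lambda\le4^r<4\lambda$. All limits below
are as $l\to\infty$, and the constants do not depend on $l$.

\emph{Step 1: a lower bound for $\lambda$.} Put $m=4^rH$ and $K=K_{1/8}$.
With positive probability the following all hold: the event of
Proposition~\ref{lower} with $h=H$, the bound $A_{Km}\le8aKm$, and the bound
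$D_H\le\lambda H\le m$. By \eqref{loynes} we obtain
$c_02^{-r}V_{r+l}\le b+8aK+1$. Thus
\begin{equation}\label{Vlambda}
V_{r+l}\le C_1\sqrt\lambda .
\end{equation}
In particular $\lambda\to\infty$.

\emph{Step 2: big service times leave lasting gaps.} For $1\le n\le h$ we have
$T(1,h)\ge T(0,0)+\sigma_{1,n}$, while $T(0,h)=T(0,0)+D_h$. Hence
\[
I_{1,h}\ge\max_{1\le n\le h}\sigma_{1,n}-D_h .
\]
The two terms on the right are independent, because $D_h$ does not involve the
service times of customer $1$. Since $I_{1,h}$ has the law of $I_{0,0}$,
\begin{equation}\label{gap}
p(y)\ge P(D_h\le y)\cdot\tfrac12\min\bigl(1,h\oo F(2y)\bigr).
\end{equation}
Let $h\le H$ be a power of two. Then $D_H$ is a sum of $H/h$ random variables,
each distributed as $D_h$. When $D_H\le\lambda H$, at least half of them are
at most $2\lambda h$. So $P(D_h\le2\lambda h)\ge1/4$.

Given $x\ge4\lambda$, apply \eqref{gap} with $y=x/2$ and with $h$ the largest
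power of two not exceeding $\min(H,x/(4\lambda))$. For large $l$ we have
$p(2\lambda)<1/8$, and it follows that
\begin{equation}\label{tail}
\min\Bigl(H,\frac x{8\lambda}\Bigr)\oo F(x)\le8\,p(x/2),\qquad x\ge4\lambda .
\end{equation}
Now $p$ is integrable and $xp(x)\to0$. For $x\ge\lambda H$, \eqref{tail} gives
$H\oo F(x)\le64p(x/2)$, and so
\begin{equation}\label{verybig}
H\,E[\sigma\1(\sigma>\lambda H)]\to0 .
\end{equation}
For $4\lambda\le x\le\lambda H$ it gives
$x^2\oo F(x)\le64\lambda\,xp(x/2)$. For $x\le4\lambda$ we use instead that
$x\oo F(x)\to0$ as $x\to\infty$. Together these yield
\begin{equation}\label{medium}
\sup_{x\le\lambda H}x^2\oo F(x)=o(\lambda).
\end{equation}

\emph{Step 3: the delay grows regularly.} We prove that, for some constant
$K'$,
\begin{equation}\label{regular}
P\Bigl(\max_{1\le h\le H}D_h/h>K'\lambda\Bigr)\to0 .
\end{equation}
Fix $M$ with $C_0E[\sigma\1(\sigma>M)]\le\theta/8$. Split each weight into
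the three parts
\[
\sigma\1(\sigma\le M),\qquad\sigma\1(M<\sigma\le\lambda H),\qquad
\sigma\1(\sigma>\lambda H).
\]
The corresponding passage times satisfy $G\le G'+G''+G'''$. By
Lemma~\ref{linear},
\begin{equation}\label{G1}
G'(m,h)\le(b+\theta)m+Ch+\xi\qquad\text{for all }m,h\ge1,
\end{equation}
where $C$ and $\xi$ do not depend on $l$.

For $h\le H$, bound $G'''(m,h)$ by the sum of all the third parts in the
$m\times H$ box. By the maximal ergodic inequality and \eqref{verybig}, with
probability tending to one,
\begin{equation}\label{G3}
G'''(m,h)\le\theta m\qquad\text{for all }m\ge1,\ h\le H .
\end{equation}

Let $q_j''$ and $V''$ refer to the distribution of the middle part. We have
$q_j''\le\min(q_j,2^{-j}\lambda H)$, so by \eqref{Vlambda},
\[
V''\le V_{r+l}+2^{-(r+l)}\lambda H\le(C_1+1)\sqrt\lambda .
\]
If $x<2^jq_j''$, then $x\le\lambda H$ and $\oo F(x)>4^{-j}$. So
\eqref{medium} gives $\sup_jq_j''=o(\sqrt\lambda)$. Consequently
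\begin{equation}\label{small}
\sum_j(q_j'')^{3/2}\le\bigl(\sup_jq_j''\bigr)^{1/6}(V'')^{4/3}
=o(\lambda^{3/4}).
\end{equation}
Fix an integer $s\ge0$ with $C_0(C_1+1)2^{-s}\le\theta/8$, and put
$\rho=4^{r+s}$. Apply Proposition~\ref{upper} to the middle part, with $r+s$
in place of $r$. The constant subtracted in \eqref{eq:upper} is at most
$\theta/4$, and by \eqref{small} the right side tends to zero. So, with
probability tending to one, $G''(\rho h,h)\le\theta\rho h/2$ for all powers of
two $h$. On this event, by enlarging a given box to one of this shape, we get
\begin{equation}\label{G2}
G''(m,h)\le\theta(m+\rho h)\qquad\text{for all }m,h\ge1 .
\end{equation}

Finally, since $\hat I\ge b+4\theta$, there is an a.s.\ finite $\xi_0$ such
that $A_{m-1}\ge(b+3\theta)m-\xi_0$ for all $m\ge1$. Insert this, \eqref{G1},
\eqref{G3} and \eqref{G2} in \eqref{loynes}. With probability tending to one,
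\[
D_h\le\xi+\xi_0+(C+\theta\rho)h\qquad\text{for all }h\le H .
\]
As $\rho\le4^{s+1}\lambda$ and $\lambda\to\infty$, this proves
\eqref{regular} with $K'=4^{s+1}\theta+1$.

\emph{Step 4: the contradiction.} Apply Lemma~\ref{sun} to the stationary
sequence $(J_{0,n})$, with $\kappa=K'\lambda$. If $\epsilon_H$ denotes the
probability in \eqref{regular}, then
\[
P(D_H\ge\lambda H)\le(1+K')\epsilon_H+E\min(J_{0,1}/\lambda,K').
\]
The right side tends to zero, because $J_{0,1}$ is finite and
$\lambda\to\infty$. But for large $l$ the number $\lambda H$ is a median of
$D_H$, so the left side is at least $1/2$.
\end{proof}

We next give a construction of fixed points, which will be used again in
Section~\ref{sec:distant}. Suppose that customers $1,2,\dots$ are all present
at time zero in front of an otherwise empty tandem. Let $T^*(i,n)$ be their
departure times, with $T^*(0,n)=T^*(i,0)=0$. The corresponding increments
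$I^*_{i,n}$ and $J^*_{i,n}$ satisfy \eqref{rec}. Moreover $T^*(i,n)$ has the
law of $G(i,n)$, and $J^*_{i,n}$ has the law of
\[
J^*(i,n):=G(i,n)-G(i,n-1).
\]

Let $m_k,N_k\to\infty$, and put $Y_n=T^*(m_k,n)/m_k$. Move the origin of the
array $(I^*_{i,n},J^*_{i,n},\sigma_{i,n},Y_n)$, extended by zeros, to an
independent uniform point of $\{1,\dots,m_k\}\times\{N_k,\dots,2N_k-1\}$.
Regard the entries as elements of the compact space $[0,\infty]$. We call any
subsequential limit in law, $(I_{i,n},J_{i,n},\sigma_{i,n},Y_n)$ with
$(i,n)\in\Z^2$, a \emph{limit field}. It is stationary in both directions. The
$\sigma_{i,n}$ are i.i.d.\ with distribution $F$, and those in the rows above
$n$ are independent of all the variables in the rows up to $n$. The sequence
$Y_n$ is stationary and nondecreasing, and so a.s.\ equals a single random
variable $Y$.

\begin{lemma}\label{limit}
Suppose that $F$ has unbounded support and that, in some limit field, the
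event $\mathcal E=\{Y<\infty,\ J_{0,0}<\infty\}$ has positive probability.
Then, conditionally on $\mathcal E$, the row $I_{\cdot,0}$ is a fixed point,
with output $I_{\cdot,1}$ and sojourn times $J_{\cdot,1}$.
\end{lemma}

\begin{proof}
Before the limit, $\sum_{i\le m_k}I^*_{i,n}=m_kY_n$. By lower semicontinuity,
$E[I_{0,0}\1(Y<K)]\le K$ for all $K$. So, on $\{Y<\infty\}$, all the $I_{i,n}$
are finite, each row has a finite pathwise mean $\hat I_n$, and \eqref{rec}
passes to the limit. We work on this event. By \eqref{rec}, the $J_{i,n}$ in a
given row are either all finite or all infinite. Let $\mathcal E_n$ be the
event that $Y<\infty$ and they are finite in row $n$. Off $\mathcal E_n$ we
have $I_{\cdot,n}=\sigma_{\cdot,n}$, and so $\hat I_n=b$.

On $\mathcal E_n$, \eqref{rec} gives
\begin{equation}\label{tele}
\sum_{i=1}^L(I_{i,n}-I_{i,n-1})=J_{L,n}-J_{0,n},
\end{equation}
and the right side is tight in $L$. Hence $\hat I_n=\hat I_{n-1}$. The idle
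times $I_{i,n}-\sigma_{i,n}$ are nonnegative and stationary, with pathwise
mean $\hat I_{n-1}-b$. On $\mathcal E_n\cap\{\hat I_{n-1}=b\}$ they therefore
all vanish, and by \eqref{tele} the sums
$\sum_{i=1}^L(\sigma_{i,n}-I_{i,n-1})$ are tight on this event. But the
$\sigma_{i,n}$ are nondegenerate and independent of row $n-1$. So the
probability that such a sum lies in a given bounded interval tends to zero,
and the event is null.

Thus $\hat I_n=\hat I_{n-1}>b$ on $\mathcal E_n$. There the idle times are
positive for infinitely many negative $i$, so that $J_{\cdot,n}$ is the
stationary regime of Loynes for the arrivals $I_{\cdot,n-1}$. We have also
shown that $\mathcal E_n\subseteq\mathcal E_{n-1}$ a.s. By stationarity, all
these events coincide a.s.\ with $\mathcal E=\mathcal E_0$. This event is
invariant under both shifts and is determined by row $0$. Conditioning on it
therefore preserves stationarity and the independence of $\sigma_{\cdot,1}$
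from $I_{\cdot,0}$.
\end{proof}

\begin{proof}[Proof that (i) implies (iii)]
If $F$ is degenerate, every constant input is a fixed point. If $F$ is
nondegenerate with bounded support, the theorem of Mairesse and Prabhakar
applies. So suppose that the support is unbounded, and fix $\theta>0$. By
Lemma~\ref{linear} and the symmetry between the two coordinates,
$EG(m,n)\le(b+\theta)n+Cm$ for some $C>0$. Take $N_k=k$ and
$m_k=\lfloor\theta k/C\rfloor$. By Lemma~\ref{cross}, for $i\le m_k$ and
$n\ge N_k$,
\[
EJ^*(i,n)\le EG(m_k,N_k)/N_k\le b+2\theta .
\]
Also $EG(m_k,2N_k)/m_k$ is bounded. So in any limit field $Y<\infty$ a.s.\ and
$EJ_{0,0}\le b+2\theta$. By Lemma~\ref{limit}, $I_{\cdot,0}$ is a fixed point.
By \eqref{rec} and Jensen's inequality,
\[
2\theta\ge E(J_{0,1}-I_{1,0})^+\ge E(\sigma_{0,1}-I_{1,0})^+
\ge E(\sigma_{0,1}-\hat I)^+ .
\]
Since $\sigma_{0,1}$ is unbounded and independent of $\hat I$, the essential
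supremum of $\hat I$ tends to infinity as $\theta\to0$. For almost every $a$
with respect to the law of $\hat I$, the conditional law of $I_{\cdot,0}$
given $\hat I=a$ is a fixed point with finite mean sojourn time. By
Lemma~\ref{ergodic} it is ergodic.
\end{proof}

\begin{remark}
It follows that every ergodic fixed point has a finite mean sojourn time.
Indeed (F) must hold, so \eqref{loynes} and Lemma~\ref{linear} give
$\limsup D_n/n\le C$ a.s.\ for a constant $C$. The ergodic theorem then gives
$EJ_{0,1}\le C$.
\end{remark}

\subsection{Example}

\begin{example}\label{example}
If $\oo F(x)\sim x^{-\alpha}$ with $\alpha>1$, fixed points exist if and only
if $\alpha>2$. To see the boundary more closely, let
\[
\oo F(x)\sim x^{-2}(\log x)^{-\beta}\qquad\text{as }x\to\infty .
\]
The variance is finite if and only if $\beta>1$, and \eqref{MP} holds if and
only if $\beta>2$. By Theorem~\ref{fixed}, fixed points exist if and only if
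$\beta>3/2$.

Take $1<\beta\le3/2$, and let customers arrive at constant intervals $a>b$.
Then the sojourn time at every station has a finite mean. To check this, apply
Lemma~\ref{linear} to the weights $\sigma\1(\sigma\le M)$, whose $\xi$ has
$E\xi^+<\infty$ by the proof of that lemma, and add up all the larger weights
in the first $n$ rows. For large $M$ this bounds $D_n$ by an integrable random
variable plus the maximum of a random walk with negative drift and finite
variance, and that maximum has a finite mean. Nevertheless there is no fixed
point and, by Theorem~\ref{distant} below, $J_{0,n}\to\infty$ in probability
however large $a$ may be.
\end{example}

\section{The load at a distant station}\label{sec:distant}

\subsection{Main result}

We return to an arbitrary input satisfying (I1) and (I2).

\begin{theorem}\label{distant}
\begin{itemize}
\item[(i)] If (F) holds, the sequence $(J_{0,n},\,n\ge1)$ is tight.
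\item[(ii)] If (F) fails, then $J_{0,n}\to\infty$ in probability and, for each
fixed $L$,
\begin{equation}\label{saturated}
P(I_{i,n}=\sigma_{i,n}\text{ for }1\le i\le L)\to1\qquad\text{as }n\to\infty .
\end{equation}
For each $a<\infty$, both limits are uniform over all inputs with
$EI_{0,0}\le a$.
\end{itemize}
\end{theorem}

\begin{remark}
For an ergodic input with mean $a$, the interdeparture times have mean $a$ at
every station, and every server is idle for a proportion $1-b/a$ of the time.
Yet in case (ii) the interdeparture times converge in law to an i.i.d.\
sequence with mean $b$. The idle time is concentrated in ever rarer and longer
gaps, between which the customers travel in convoys.
\end{remark}

\subsection{Proof of Theorem~\ref{distant}}

Let $Z_n$ be the smallest maximising $m$ in \eqref{loynes}. Since
$J_{0,n}=D_n-D_{n-1}$, we have, for $n\ge2$,
\begin{equation}\label{sandwich}
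J^*(Z_{n-1},n)\le J_{0,n}\le J^*(Z_n,n).
\end{equation}
By Lemma~\ref{cross}, $J^*(m,n)$ is nondecreasing in $m$. So the task is to
locate $Z_n$.

\begin{proof}[Proof of (i)]
Given $\epsilon>0$, choose $\theta>0$ with
$P(\hat I\ge b+3\theta)\ge1-\epsilon$. On this event,
$A_{m-1}\ge(b+2\theta)m-\xi_0$ for all $m$, with $\xi_0$ finite.
Lemma~\ref{linear} then gives $0\le D_n\le-\theta Z_n+Cn+\xi+\xi_0$. So there
is an integer $K$ such that $P(Z_n\le Kn)\ge1-2\epsilon$ for all $n$. By
\eqref{sandwich}, $J_{0,n}\le J^*(Kn,n)$ with at least this probability.
Finally, by Lemmas~\ref{cross} and \ref{linear},
\[
EJ^*(Kn,n)\le EG(Kn,n)/n\le(b+\theta)K+C .\qedhere
\]
\end{proof}

\begin{proof}[Proof of (ii)]
Here $V=\infty$, and so $F$ has unbounded support. Fix $\epsilon>0$. Choose
$a_\epsilon$ with $P(A_m>a_\epsilon m)\le\epsilon$ for all $m$. If
$EI_{0,0}\le a$, we may take $a_\epsilon=a/\epsilon$. Put
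$\Gamma=(1+b+a_\epsilon K_\epsilon)/c_0$.

For large $n$, define $h=2^l$ by $h\le n-1<2h$. As a function of $r$, the
quantity $2^{-r}V_{r+l}$ exceeds $\Gamma$ at $r=0$, and tends to zero as
$r\to\infty$ by \eqref{qsmall}. So we can choose $r$ with
$2^{-r}V_{r+l}\ge\Gamma>2^{-r-1}V_{r+1+l}$. Then
\begin{equation}\label{choice}
\Gamma\le2^{-r}V_{r+l}\le2\Gamma ,
\end{equation}
and $r\to\infty$ as $n\to\infty$ because $V_l\to\infty$. Put $m=4^rh$ and
$k=r+l$. Proposition~\ref{lower} and \eqref{loynes} give
\begin{equation}\label{Dlarge}
P(D_{n-1}<m)\le2\epsilon .
\end{equation}

Next let $m'=4^{-s}m$, where $s\ge1$ is a constant to be chosen. The
$m'\times4h$ box has $4^{k+1-s}$ sites. So it contains a weight exceeding
$w_k$ with probability at most $4^{1-s}$. The truncated weights
$\min(\sigma,w_k)$ have a value of $V$ which is at most $V_k+q_k\le2V_k$.
Apply \eqref{eq:mean} to them, with $r-s-1$ in place of $r$ and $4h$ in place
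of $h$. By \eqref{choice}, their passage time through this box has mean at
most $C_0'm'(b+2^{s+3}\Gamma)$. Since $2n\le4h$, Markov's inequality gives
\begin{equation}\label{Gsmall}
P\bigl(G(m',2n)\ge m\bigr)\le4^{1-s}+C_0'4^{-s}(b+2^{s+3}\Gamma)\le\epsilon ,
\end{equation}
provided that $s$ is large enough, depending only on $b$, $\epsilon$ and
$\Gamma$.

Outside the events in \eqref{Dlarge} and \eqref{Gsmall} we have $Z_{n-1}>m'$.
So, by \eqref{sandwich}, for every $t<\infty$,
\begin{equation}\label{reduce}
P(J_{0,n}\le t)\le3\epsilon+P\bigl(J^*(m',n)\le t\bigr).
\end{equation}
We claim that $\limsup_nP(J^*(m',n)\le t)\le\epsilon$. If not, this
probability exceeds $\epsilon+\eta$, for some $\eta>0$, along a subsequence.
Form a limit field along this subsequence, with $(m',n)$ in the role of
$(m_k,N_k)$. For $1\le i\le m'$ and $n\le n'<2n$, Lemma~\ref{cross} and
\eqref{Gsmall} give
\[
P\bigl(J^*_{i,n'}\le t,\ Y_{n'}\le4^s\bigr)
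\ge P\bigl(J^*(m',n)\le t\bigr)-P\bigl(G(m',2n)>m\bigr)\ge\eta .
\]
The event on the left is closed, so $P(J_{0,0}\le t,\,Y\le4^s)\ge\eta$ in the
limit field. By Lemma~\ref{limit} there is a fixed point, which contradicts
Theorem~\ref{fixed}. This proves the claim. Now \eqref{reduce} gives
$\limsup_nP(J_{0,n}\le t)\le4\epsilon$. The input entered only through
$a_\epsilon$, so this bound has the stated uniformity.

Finally, each row of interdeparture times has pathwise mean $\hat I$. Hence
\[
P(I_{i,n-1}>t)\le E\min(1,\hat I/t)\qquad\text{for all }n .
\]
By \eqref{rec}, $I_{i,n}=\sigma_{i,n}$ whenever $I_{i,n-1}\le t<J_{i-1,n}$.
Letting $n\to\infty$ and then $t\to\infty$ gives \eqref{saturated}.
\end{proof}

\appendix
\section{Appendix}

The first lemma is a finite-horizon form of the reverse maximal inequality of
ergodic theory; compare Ornstein (1971).

\begin{lemma}\label{sun}
Let $(X_n,\,n\ge1)$ be a stationary sequence of finite nonnegative random
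variables, with partial sums $S_n$. Let $H\ge1$ be an integer, let
$\kappa,\lambda>0$, and put $\epsilon=P(\max_{1\le h\le H}S_h/h>\kappa)$. Then
\[
P(S_H\ge\lambda H)\le\epsilon+
\frac{E\min(X_1,\kappa)+\kappa\epsilon}\lambda .
\]
\end{lemma}

\begin{proof}
For $0\le n\le H$ put $R_n=\max_{n\le n'\le H}(S_{n'}-S_n-\kappa(n'-n))$. Then
$R_H=0$, and $P(R_n>0)\le\epsilon$ by stationarity. Also
\[
R_{n-1}=(R_n+X_n-\kappa)^+\ge R_n+(X_n-\kappa)^+-\kappa\1(R_n>0).
\]
Summing over $n$ shows that, on the event $\{R_0=0\}$,
\[
S_H\le\sum_{n=1}^H\bigl(\min(X_n,\kappa)+\kappa\1(R_n>0)\bigr).
\]
Markov's inequality completes the proof.
\end{proof}

The next lemma is the standard consequence of the crossing of paths.

\begin{lemma}\label{cross}
The increment $J^*(m,n)=G(m,n)-G(m,n-1)$ is nondecreasing in $m$, and
stochastically nonincreasing in $n$. In particular
$EJ^*(m,n)\le EG(m,n)/n$.
\end{lemma}

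\begin{proof}
Write $g(u,x)$ for the largest weight of a path from $u$ to $x$. Let
$x=(0,n)$ and $x'=(0,n-1)$. Let $u'$ lie weakly to the left of and weakly
above $u$, with both points at most $x'$ in each coordinate. Any path from $u$
to $x$ meets any path from $u'$ to $x'$. Exchanging their final parts gives
\[
g(u,x)-g(u,x')\le g(u',x)-g(u',x').
\]
Taking $u=(1-m,1)$ and $u'=(-m,1)$ proves monotonicity in $m$ for $n\ge2$, and
the case $n=1$ is obvious. Taking $u=(1-m,1)$ and $u'=(1-m,2)$ bounds
$J^*(m,n)$, for $n\ge3$, by a copy of $J^*(m,n-1)$. Also $J^*(m,2)$ is at most
the total weight of the second row, which is a copy of $J^*(m,1)$. The last
assertion follows from $G(m,n)=\sum_{j\le n}J^*(m,j)$.
\end{proof}

The last lemma uses the coupling method of Chang (1994) and Prabhakar (2003).

\begin{lemma}\label{ergodic}
Suppose that $F$ has unbounded support. Then a fixed point with constant
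pathwise mean and finite mean sojourn time is ergodic.
\end{lemma}

\begin{proof}
Feed two independent copies $I_{\cdot,0}$ and $\tilde I_{\cdot,0}$ of the
fixed point into tandems with the same service times. We first show that
\begin{equation}\label{couple}
\liminf_{n\to\infty}E|I_{0,n}-\tilde I_{0,n}|=0 .
\end{equation}
Move the origin to a uniform row in $\{1,\dots,N\}$, and take a subsequential
limit in law as $N\to\infty$. Each tandem separately is stationary from row to
row, so we have tightness, and uniform integrability of the interdeparture
times. The limit is a pair of solutions of \eqref{rec}, jointly stationary in
both directions. Their common service times in row $1$ are independent of row
$0$ of both solutions. It is enough to show that, in this limit,
$u=I-\tilde I$ vanishes.

Put $v=J-\tilde J$. From \eqref{rec},
\[
|u_{i,1}|+|v_{i,1}|=|u_{i,0}-v_{i-1,1}|\le|u_{i,0}|+|v_{i-1,1}| .
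\]
The two outer expressions have the same finite mean. So equality holds a.s.,
which means that $u_{i,0}v_{i-1,1}\le0$ for all $i$.

Suppose that $u_{i,0}>0>u_{j,0}$ with positive probability, for some
$1\le i<j$. Since $F$ has unbounded support, with positive probability we have
in addition $\sigma_{0,1}>\sum_{k=1}^j(I_{k,0}+\tilde I_{k,0})$. Neither
server is then idle before customers $1,\dots,j$, so
$v_{k,1}=v_{k-1,1}-u_{k,0}$ for $1\le k\le j$. Now $u_{i,0}>0$ implies
$v_{i-1,1}\le0$, and hence $v_{i,1}<0$. By induction, $u_{k,0}\ge0$ and
$v_{k,1}<0$ for $i<k\le j$. This contradicts $u_{j,0}<0$.

So no positive term of $u_{\cdot,0}$ is followed by a negative one. By
stationarity and recurrence, this sequence a.s.\ does not take both signs. Its
pathwise mean is zero, so it vanishes. This proves \eqref{couple}.

Now let $\phi$ be a bounded Lipschitz function of finitely many coordinates,
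and let $\hat\phi$ be its pathwise average over shifts. The random variable
$\hat\phi(I_{\cdot,n})$ is invariant under shifts of the customer index. Since
the columns of service times are i.i.d.\ and independent of the input, it is
a.s.\ a function of $I_{\cdot,0}$ alone. Hence $\hat\phi(I_{\cdot,n})$ and
$\hat\phi(\tilde I_{\cdot,n})$ are independent, and each has the law of
$\hat\phi(I_{\cdot,0})$. Their mean absolute difference is at most a constant
times $E|I_{0,n}-\tilde I_{0,n}|$. By \eqref{couple}, $\hat\phi(I_{\cdot,0})$
is a.s.\ constant. As $\phi$ was arbitrary, the fixed point is ergodic.
\end{proof}

\end{document}
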